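\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Is}{Is}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Homeo}{Homeo}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hyperbolic approximate groups with non-laminar boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

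\begin{abstract}
We construct hyperbolic approximate groups whose Gromov boundary is not homeomorphic to the boundary of any laminar hyperbolic approximate group. In particular, these boundaries occur neither for hyperbolic groups nor for hyperbolic model sets. Our examples act geometrically by isometries on locally finite graphs, are uniform approximate lattices in the isometry groups of these graphs, and realize infinitely many homeomorphism types.

It follows that Meyer's theorem on approximate lattices fails even up to quasi-isometry. It also follows that the hyperbolic approximate groups of Cordes, Hartnick and Toni\'c can be told apart from hyperbolic groups by topology alone. The proof combines a rigidity theorem for boundary homeomorphisms with an obstruction in second homology, and uses the recent discovery of hyperbolic groups which are not residually finite.
\end{abstract}

\maketitle
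\tableofcontents

\section{Introduction}

This article shows that approximate groups have large-scale geometries which cannot be obtained from groups, not even by cutting and projecting. We first recall the two questions which lead to this problem, then state our results, and close the introduction with a description of the mechanism behind them. Our terminology is that of \cite{CHT}.

\subsection{Some historical context}

A symmetric subset $\Lambda$ of a group is an \emph{approximate subgroup} if it contains the identity and $\Lambda^2\subset\Lambda F$ for some finite set $F$. If $\Lambda^\infty$ is the group generated by $\Lambda$, then $(\Lambda,\Lambda^\infty)$ is an \emph{approximate group}. The best understood approximate groups are the following ones.

\begin{definition}\label{DefLaminar}
A \emph{good model} for an approximate group $(\Xi,\Xi^\infty)$ is a homomorphism $\tau\colon\Xi^\infty\to H$ into a locally compact group such that $\tau(\Xi)$ is relatively compact and $\tau^{-1}(U)\subset\Xi$ for some identity neighborhood $U$. An approximate group is \emph{laminar} if it is commensurable to one which admits a good model.
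\end{definition}

Groups are laminar, as one sees by taking $H$ trivial. So are \emph{model sets}: if a lattice in a product $G\times H$ of locally compact groups projects injectively to $G$, then these are obtained by intersecting the lattice with a strip $G\times W$, where $W$ is a compact symmetric identity neighborhood, and projecting to $G$.

\begin{remark}[From Meyer sets to non-laminar approximate lattices]
Meyer \cite{Meyer} proved that every uniform approximate lattice in an abelian locally compact group is commensurable to a model set. Bj\"orklund and Hartnick \cite[Problem 1]{BH} asked whether this remains true without commutativity. The answer is positive for amenable groups, by work of Machado \cite{MachadoAmenable}, and for semisimple groups, by work of Hrushovski \cite{Hrushovski}. It is negative in general: Hrushovski found a non-laminar approximate lattice in a central extension of $\mathrm{SL}_2(\mathbb R)$, and Machado \cite{MachadoLinear} showed that in linear groups the failure of laminarity is governed by quasi-cocycles.

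Twisting a uniform model set by a quasi-cocycle changes its commensurability class. It does not change the ambient group, and hence it does not change the quasi-isometry type. This leaves open whether laminarity restricts the geometry of an approximate group at all.
\end{remark}

\begin{remark}[The search for hyperbolic examples]
Cordes, Hartnick and Toni\'c \cite{CHT} associate with every geometrically finitely-generated approximate group an internal quasi-isometry type, whose proper geodesic representatives are called \emph{apogees}. If these are Gromov hyperbolic, then the approximate group is called \emph{hyperbolic}, and it has a Gromov boundary $\partial\Lambda$ which is well-defined up to homeomorphism. They show that such boundaries share many properties with boundaries of hyperbolic groups, and that in asymptotic dimension $1$ every non-elementary hyperbolic approximate group is quasi-isometric to a free group. They ask whether \emph{any} hyperbolic approximate group fails to be quasi-isometric to a hyperbolic group \cite[Sec.\ 1.6 and Ch.\ 5]{CHT}. Outside of negative curvature, a model set which is not quasi-isometric to a finitely-generated group was already given in \cite[Ex.\ 2.21]{BH}.
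\end{remark}

\subsection{Statement of the results}

We settle both questions with the same examples. The invariant which distinguishes them is the homeomorphism type of the boundary.

\begin{theorem}[Non-laminar boundaries]\label{Main}
There exist a connected locally finite hyperbolic graph $X$ and a countable approximate group $(\Lambda,\Lambda^\infty)$ with the following properties.
\begin{enumerate}[(i)]
\item $(\Lambda,\Lambda^\infty)$ acts geometrically by isometries on $X$, and $\Lambda$ is a uniform approximate lattice in $\Is(X)$. In particular, it is an undistorted hyperbolic approximate group with apogee $X$.
\item The complement of every finite subset of $\partial\Lambda=\partial X$ is connected.
\item No laminar hyperbolic approximate group has a boundary homeomorphic to $\partial\Lambda$. In particular, $\partial\Lambda$ is not homeomorphic to the boundary of a hyperbolic group.
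\end{enumerate}
Infinitely many homeomorphism types of such boundaries occur.
\end{theorem}

\begin{corollary}[Failure of Meyer's theorem up to quasi-isometry]\label{MainCor}
Let $\Lambda$ and $X$ be as in Theorem \ref{Main}.
\begin{enumerate}[(i)]
\item $\Lambda$ is not quasi-isometric to any laminar geometrically finitely-generated approximate group. In particular, it is not quasi-isometric to a finitely-generated group.
\item Although $\Is(X)$ contains a uniform approximate lattice, no compactly generated locally compact second countable group which is quasi-isometric to $X$ contains a uniform model set.
\end{enumerate}
\end{corollary}

\begin{remark}[On the scope of the theorem]
The proof uses a torsion-free hyperbolic group of cohomological dimension $2$ which is not residually finite. Such groups were found in 2026 \cite{OpenAI,SandhuThom,LeeMiasnikov}, and we use them only through Theorem \ref{NonRF}. The other results that we import, apart from the foundations in \cite{CHT}, are collected in Appendix \ref{Background}.

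Our boundaries contain $3$-spheres, so our examples have asymptotic dimension at least $4$. We do not treat lower dimensions. We also do not decide whether a hyperbolic uniform \emph{model set} can fail to be quasi-isometric to a group, which is asked in \cite[Sec.\ 5.1]{CHT}.
\end{remark}

\subsection{The mechanism behind the examples}

The boundary of $X$ contains a family of \emph{pieces}, and a homeomorphism of $\partial X$ which preserves a piece acts on it as an element of a specific hyperbolic group $R$. Suppose that a hyperbolic group $\Delta$ had boundary $\partial X$. The stabilizer of a piece would then be a finite extension of a finite index subgroup of $R$. We arrange that certain surface subgroups of $R$ lie in every finite index subgroup. Lifting the surface relation to $\Delta$ produces, for each of these surfaces, an element $x\in\Delta$ of finite order. A homology between the surfaces shows that every such element has the form
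\[
x=(x'x'')^2,
\]
where $x'$ and $x''$ are commuting elements of the same kind. Since their orders are bounded, all of these elements have odd order. However, a second family of pieces forces them to have even order. For a laminar approximate group the same argument can be run inside the kernel of a good model.

A non-laminar approximate group escapes this contradiction because the elements $x$ may have infinite order. The equation $1=2(\zeta+\bar\zeta)$ has a solution $\zeta\in\C$ of modulus one. This lets us realize the elements $x$ as translations of the Euclidean plane, all of the same length, and then cut the plane down to a bounded window by means of a quasi-cocycle.

\begin{remark}[Origin of the ingredients]
The idea of making a boundary topologically rigid by gluing along a pattern of subspaces, and of recognizing spheres by dimension theory, is due to Kapovich and Kleiner \cite{KK}. Groups which commensurate a planar lattice by rotations of infinite order were introduced by Leary and Minasyan \cite{LM}. The maximizing paths in Section \ref{SecLattices} adapt an argument of Neumann and Reeves \cite{NR}, and approximate lattices are built from quasi-cocycles in \cite{Hrushovski,MachadoLinear}. The phenomenon of central elements which survive in every finite index subgroup goes back to Deligne \cite{Deligne}.
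\end{remark}

\section{Trees of hyperbolic spaces}\label{SecTrees}

All groups and spaces in this article are assembled by a single gluing procedure, which we describe in this section. We write $\partial Y$ for the limit set of a quasi-convex subset or subgroup $Y$. A finite family $(H_i)$ of quasi-convex subgroups of a hyperbolic group is \emph{almost malnormal} if
\[
g\,\partial H_i\cap\partial H_j\neq\emptyset\quad\Longrightarrow\quad i=j\text{ and }g\in H_i.
\]
This agrees with the usual algebraic definition (Remark \ref{QCFacts}). If such a family lies in an almost malnormal subgroup of a larger hyperbolic group, then it is almost malnormal in the larger group. A \emph{sphere} always means a topologically embedded $3$-sphere.

\begin{definition}\label{DefSeparated}
Consider a finite connected graph of groups in which every edge joins a \emph{black} and a \emph{white} vertex, and in which every vertex group $\Gamma_v$ comes with a normal subgroup $K_v$. We call it \emph{separated} if the following hold.
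\begin{enumerate}[(S1)]
\item Each quotient $\bar\Gamma_v:=\Gamma_v/K_v$ is a hyperbolic group.
\item If $e$ joins the black vertex $b$ to the white vertex $w$, then $K_w\le\Gamma_e$, and $K_w$ is identified with a finite index subgroup of $K_b$. The images of $\Gamma_e$ in $\bar\Gamma_b$ and $\bar\Gamma_w$ are quasi-convex.
\item For each white vertex $w$, the groups $\Gamma_e/K_w$ of the incident edges form an almost malnormal family in $\bar\Gamma_w$.
\end{enumerate}
We call it \emph{discrete} if moreover all $K_v$ are trivial.
\end{definition}

\begin{construction}[The associated graph]\label{ConstrX}
Let $\Gamma$ be the fundamental group and $T$ the Bass--Serre tree of a separated graph of groups. To each vertex $v$ of $T$ we assign, $\Gamma$-equivariantly, a locally finite Cayley graph $X_v$ of $\bar\Gamma_v$. In each $\Gamma$-orbit of edges of $T$ we pick one edge, say from $b$ to $w$, join a vertex of $X_b$ to a vertex of $X_w$, and add all $\Gamma$-translates of the new edge. The resulting graph $X$ is connected, and it is locally finite by (S2). The group $\Gamma$ acts on it with finitely many orbits of vertices, and every vertex of $X_v$ has stabilizer $K_v$.

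For an edge $e$ of $T$ from $b$ to $w$, let $X_e\subset X_w$ be the set of white endpoints of the new edges over $e$. This is a coset of $\Gamma_e/K_w$, and crossing the new edges defines a quasi-isometric embedding $X_e\to X_b$. For a subtree $T'$ we denote by $X_{T'}$ the part of $X$ over $T'$.
\end{construction}

\begin{proposition}[Boundaries of separated graphs of groups]\label{TreeProp}
In the situation of Construction \ref{ConstrX} the following hold.
\begin{enumerate}[(i)]
\item $X$ is hyperbolic, and the subgraphs $X_{T'}$ are uniformly quasi-isometrically embedded, hence uniformly quasi-convex.
\item If $v\ne v'$ are vertices of $T$, then $\partial X_v\cap\partial X_{v'}=\bigcap_{e\subset[v,v']}\partial X_e$. This set is empty if $[v,v']$ has a white interior vertex.
\item If $\dim\partial X_e\le1$ for all $e$, then every sphere in $\partial X$ lies in some $\partial X_v$.
\item In the discrete case $\Gamma$ is hyperbolic, its vertex groups are quasi-convex, and the black vertex groups form an almost malnormal family.
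\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $e\neq e'$ are edges at a white vertex $w$, then by (S3) the nearest point projection of $X_{e'}$ to $X_e$ in $X_w$ has uniformly bounded diameter. A hallway of length four crosses some white vertex space from one edge space to another. If it is $\rho$-thin, then its two sides make this crossing at a mutual distance which is bounded in terms of $\rho$. The girth of such hallways is therefore bounded in terms of $\rho$, and $X$ is hyperbolic by Theorem \ref{BF}.

To see that $X_{T'}$ is quasi-isometrically embedded we define a retraction $X\to X_{T'}$, separately on the branch behind each edge $e$ which leaves $T'$. Suppose first that the outer endpoint $w$ of $e$ is white. Project $X_w$ to $X_e$, send the whole branch behind any other edge $e'$ at $w$ to one point in the projection of $X_{e'}$, and then cross $e$. Suppose next that the outer endpoint $b$ is black. Retract the branches behind the other edges at $b$ to $X_b$ as in the first case, project to the image of $X_e$, and cross $e$. The resulting retraction is coarsely Lipschitz for the path metric of $X_{T'}$, with constants independent of $T'$.

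(ii) An edge $e$ of $T$ cuts $X$ into two quasi-convex halves $X_e^+$ and $X_e^-$. A geodesic ray which stays close to both halves stays close to $X_e$, hence
\begin{equation}\label{Halves}
\partial X=\partial X_e^+\cup\partial X_e^-\quad\text{and}\quad\partial X_e^+\cap\partial X_e^-=\partial X_e.
\end{equation}
This implies the first claim, and the second one follows from (S3).

(iii) Let $S$ be a sphere. By Theorem \ref{Dimension} the set $S\setminus\partial X_e$ is connected and dense in $S$. By \eqref{Halves}, $S$ thus lies in the limit set of exactly one half, and we orient $e$ towards this half. Along an infinite oriented ray in $T$ the corresponding halves would be uniformly quasi-convex and leave every ball, so that their limit sets would shrink to a point. Hence there is a vertex $v$ towards which all incident edges point. A geodesic ray from $X_v$ to a point of $S$ then stays uniformly close to each half containing $X_v$ of each edge at $v$. It follows that the ray stays close to $X_v$, and so $S\subset\partial X_v$.

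(iv) Here $\Gamma$ acts geometrically on $X$, and any two distinct black vertices of $T$ are separated by a white one. The claim follows from (i) and (ii).
\end{proof}

\begin{remark}[Extending cohomology classes]\label{MV}
By the Mayer--Vietoris sequence, classes in $H^2(\Gamma_v;L)$ which agree on the edge groups are the restrictions of a class in $H^2(\Gamma;L)$. Here $L$ is any abelian group with trivial action. If an edge group is free, then there is no condition at this edge.
\end{remark}

\section{Approximate lattices from Euclidean stabilizers}\label{SecLattices}

In this section we show that a cocompact action on a hyperbolic graph contains a geometric action of an approximate group, provided that the stabilizers are Euclidean lattices which are identified with each other by rotations.

\begin{proposition}[Cutting down the stabilizers]\label{Cut}
Let a countable group $\Gamma$ act on a connected locally finite hyperbolic graph $X$ with finitely many orbits of vertices. Let $V$ be a Euclidean vector space of dimension $n\ge1$ and let $\theta\colon\Gamma\to\mathrm O(V)$ be a homomorphism. Assume that for every vertex $x$ there is an isomorphism $\lambda_x$ from the stabilizer $\Gamma_x$ onto a lattice in $V$ such that
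\begin{enumerate}[({E}1)]
\item $\lambda_{\gamma x}(\gamma k\gamma^{-1})=\theta(\gamma)\lambda_x(k)$ for all $\gamma\in\Gamma$ and $k\in\Gamma_x$;
\item $\lambda_x=\lambda_y$ on $\Gamma_x\cap\Gamma_y$ whenever $x$ and $y$ are adjacent.
\end{enumerate}
Then some approximate subgroup $\Lambda\subset\Gamma$ acts geometrically on $X$.
\end{proposition}

\begin{proof}
We may assume that $X$ has no loops or multiple edges. Since $\Gamma_x$ is abelian, (E1) shows that $\theta$ is trivial on $\Gamma_x$.

\emph{Step 1: An invariant connection.} Choose $g_x\in\Gamma$ such that $g_x^{-1}x$ depends only on the orbit of $x$, and set $b(\gamma,x):=\lambda_{\gamma x}(\gamma g_xg_{\gamma x}^{-1})$. By (E1),
\[
b(\gamma\eta,x)=b(\gamma,\eta x)+\theta(\gamma)b(\eta,x),\qquad b(k,x)=\lambda_x(k)\quad(k\in\Gamma_x).
\]
There is a $V$-valued function $\alpha$ on oriented edges such that
\begin{equation}\label{Rule}
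\alpha(\gamma x,\gamma y)=\theta(\gamma)\alpha(x,y)+b(\gamma,y)-b(\gamma,x).
\end{equation}
Indeed, this rule is compatible with products, and by (E2) it is vacuous when $\gamma$ fixes $x$ and $y$. We may thus prescribe $\alpha$ arbitrarily on orbit representatives. After antisymmetrizing we have $\alpha(y,x)=-\alpha(x,y)$.

For an edge path $p$ of length $|p|$, let $\alpha(p)$ be the sum of $\alpha$ over its edges. If $c$ is a closed path, then $\alpha(\gamma c)=\theta(\gamma)\alpha(c)$, so $\alpha$ is bounded on closed paths of bounded length. By the linear isoperimetric inequality there is $\kappa>0$ such that $\|\alpha(c)\|\le\kappa|c|$ for all closed paths $c$.

\emph{Step 2: Maximizing paths.} For a unit vector $\xi\in V$ define
\[
\omega_\xi(x,y):=\sup\{\langle\alpha(p),\xi\rangle-3\kappa|p|\;:\;p\text{ is a path from }x\text{ to }y\}.
\]
The value of a path $p$ exceeds the value of a geodesic with the same endpoints by at most $\kappa(4d(x,y)-2|p|)$. Hence the supremum is attained, it is continuous in $\xi$, and maximizing paths satisfy $|p|\le2d(x,y)$. Subpaths of maximizing paths are maximizing, so these paths are uniform quasi-geodesics.

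Every geodesic triangle has a \emph{center}, i.e.\ a vertex which is uniformly close to all three sides. By the Morse lemma there is $r_0$ such that, if $m$ is a center of a triangle with vertices $x,y,z$, then every maximizing path from $x$ to $y$ passes within $r_0$ of $m$. Inserting a detour to $m$ and back shows that
\begin{equation}\label{Additive}
0\le\omega_\xi(x,y)-\omega_\xi(x,m)-\omega_\xi(m,y)\le6\kappa r_0.
\end{equation}
Let $\sigma$ be the invariant probability measure on the unit sphere of $V$, and set
\[
\omega(x,y):=n\int\omega_\xi(x,y)\,\xi\,d\sigma(\xi).
\]
Since $\omega_\xi(y,x)=\omega_{-\xi}(x,y)$, we have $\omega(y,x)=-\omega(x,y)$. Summing \eqref{Rule} along paths gives
\[
\omega_\xi(\gamma x,\gamma y)=\omega_{\theta(\gamma)^{-1}\xi}(x,y)+\langle b(\gamma,y)-b(\gamma,x),\xi\rangle.
\]
As $n\int\langle u,\xi\rangle\xi\,d\sigma(\xi)=u$ for all $u\in V$, it follows that $\omega$ satisfies \eqref{Rule} for \emph{all} pairs of vertices. Finally, applying \eqref{Additive} to the three sides of a triangle and using antisymmetry, we find a constant $r_1$ such that
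\[
\|\omega(x,y)+\omega(y,z)-\omega(x,z)\|\le r_1\quad\text{for all }x,y,z.
\]

\emph{Step 3: The approximate subgroup.} Fix a vertex $o$ and set $f(\gamma):=b(\gamma,o)-\omega(o,\gamma o)$. For $\gamma,\eta\in\Gamma$ and $k\in\Gamma_o$ we have
\[
f(\gamma)+\theta(\gamma)f(\eta)-f(\gamma\eta)=\omega(o,\gamma\eta o)-\omega(o,\gamma o)-\omega(\gamma o,\gamma\eta o)
\]
and $f(\gamma k)=f(\gamma)+\theta(\gamma)\lambda_o(k)$. The first expression has norm at most $r_1$, and it vanishes for $\eta=\gamma^{-1}$. As $f(e)=0$, this gives $\|f(\gamma^{-1})\|=\|f(\gamma)\|$.

Let $r$ be the covering radius of the lattice $\lambda_o(\Gamma_o)$, and set $\Lambda:=\{\gamma\in\Gamma:\|f(\gamma)\|\le r\}$. This set is symmetric, contains $e$, and meets every coset $\gamma\Gamma_o$ in a finite non-empty set. Its action on $X$ is therefore proper and cobounded. If $\gamma\in\Lambda^2$, then $\|f(\gamma)\|\le2r+r_1$, and any $k\in\Gamma_o$ with $\gamma k\in\Lambda$ satisfies $\|\lambda_o(k)\|\le3r+r_1$. There are only finitely many such $k$, so $\Lambda$ is an approximate subgroup.
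\end{proof}

\section{Rigid envelopes}\label{SecEnvelopes}

We now embed a given hyperbolic group into a larger one whose boundary contains an easily recognized family of spheres. These spheres will later serve as coordinate charts which boundary homeomorphisms must respect.

\subsection{The right-angled 120-cell}

\begin{notation}\label{Cell}
Consider the tiling of $\bH^4$ by regular right-angled $120$-cells (see e.g.\ \cite{Davis}). Let $W$ be the reflection group of a tile and let $\widehat W\supset W$ be the full symmetry group of the tiling. Both are cocompact lattices. The reflection hyperplanes of $W$ are called \emph{walls}. Two distinct walls are either orthogonal or have disjoint closures in $\bH^4\cup S^3$, and orthogonal walls lie in different $W$-orbits.

A non-empty intersection of two, three or four distinct walls is called a \emph{plane}, a \emph{line} or a \emph{vertex}, respectively. The four lines through a vertex are mutually orthogonal, and any two of them span a plane. The group $\widehat W$ is transitive on vertices, and a vertex stabilizer induces all signed permutations of the four lines. The boundary $\partial p\subset S^3$ of a plane $p$ is called a \emph{plane circle}. There are finitely many $W$-orbits of planes, and the stabilizer $W_p$ of $p$ acts cocompactly on $p$.
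\end{notation}

\begin{lemma}[Rigidity of the circle pattern]\label{Pattern}
Two distinct plane circles meet in at most two points. Every homeomorphism $\varphi$ of $S^3$ which permutes the plane circles is induced by an element of $\widehat W$.
\end{lemma}

\begin{proof}
If two distinct plane circles meet, then the walls containing the two planes have a common point at infinity and are hence pairwise orthogonal. There are thus exactly three such walls, and the circles meet in the two endpoints of a line. Every line arises in this way, so $\varphi$ permutes the lines and preserves their inclusions in planes.

Two distinct lines meet if and only if they lie in a common plane and their endpoints are linked in its circle. This relation is preserved by $\varphi$. Since no hyperbolic triangle has three right angles, the vertices correspond to the quadruples of pairwise meeting lines. Thus $\varphi$ also permutes the vertices.

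Let $\ell$ be a line in a plane $p$. Through each vertex $x\in\ell$ passes exactly one other line $\ell_x\subset p$. These lines are pairwise disjoint, and each has one endpoint in each of the two arcs of $\partial p\setminus\partial\ell$. The order of these endpoints along either arc is the order of the vertices along $\ell$. Hence $\varphi$ respects the order of the vertices on oriented lines.

After composing with an element of $\widehat W$ we may assume that $\varphi$ fixes some vertex $x$ and the eight endpoints of the lines through $x$. Let $y$ be a neighbor of $x$ on a line $\ell$. Then $\varphi$ fixes $y$. For each of the three planes $p\supset\ell$ it preserves $p$ and, since it fixes the endpoints of $\ell_x$, both arcs of $\partial p\setminus\partial\ell$. It therefore fixes both endpoints of $\ell_y$. By induction $\varphi$ fixes the endpoints of all lines. These are dense in $S^3$, so $\varphi$ is the identity.
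\end{proof}

\begin{lemma}[Two kinds of subgroups]\label{Subgroups}
\begin{enumerate}[(i)]
\item For every plane $p$ the subgroup $W_p$ is almost malnormal in $W$.
\item For every $n$ there are free subgroups $Y_1,\dots,Y_n$ of $W$ of rank $3$ which form an almost malnormal family in $\widehat W$. Their limit sets are disjoint from all plane circles.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $w\in W$ and suppose that $w\partial p$ meets $\partial p$. Each wall containing $p$ then shares a point at infinity with its $w$-translate. As they cannot be orthogonal, they are equal. Thus $wp=p$.

(ii) The lattice $\widehat W$ has no non-trivial finite normal subgroup. By Theorem \ref{Malnormal} we find an almost malnormal non-abelian free subgroup $F$ of $\widehat W$, then a subgroup $F'\le F\cap W$ of rank $2$ which is malnormal in $F$, and then a malnormal subgroup of $F'$ of rank $3n$. All of these are quasi-convex. Divide a basis of the last group into triples and let $Y_1,\dots,Y_n$ be the groups they generate. If a point of $\partial Y_i$ were on a plane circle, then it would be fixed by a reflection. This reflection would lie in $Y_i$ by almost malnormality, but $Y_i$ is torsion-free.
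\end{proof}

\subsection{Envelopes and their spheres}

Throughout this subsection, $B$ is a hyperbolic group whose boundary contains no sphere.

\begin{construction}[Rigid envelope]\label{Envelope}
Choose a finite generating family $(s_i)_{i\in I}$ of $B$ which contains the identity and has $|I|\ge2$. Set
\[
B^*:=B*\langle y_0,y_1,y_2\rangle\quad\text{and}\quad Y_i:=\langle y_0s_i,y_1,y_2\rangle\quad(i\in I),
\]
where $y_0,y_1,y_2$ are free generators. Then $B^*=B*Y_i$ for every $i$, the groups $Y_i$ together generate $B^*$, and they all contain $\langle y_1,y_2\rangle$. We identify the $Y_i$ with subgroups of $W$ as in Lemma \ref{Subgroups}.(ii).

For each $i\in I$, amalgamate a copy $W_i$ of $W$ to $B^*$ along $Y_i$, and call the resulting group $R=R(B)$. Then, for each $i\in I$ and for one plane $p$ from each $W$-orbit, amalgamate a further copy of $W$ to $R$ along the subgroup $W_p$ of $W_i$. Call the resulting group $R^+=R^+(B)$.

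Each of the three steps in $B\le B^*\le R\le R^+$ is a discrete separated graph of groups, in which the old group is black and the new groups are white. By Proposition \ref{TreeProp} all of these groups are hyperbolic, and each is almost malnormal in the next. By Remark \ref{MV} every class in $H^2(B;L)$ extends to $R^+$: we extend it by zero over all new vertex groups.
\end{construction}

The translates of $\partial W_i$ in $\partial R^+$ are called \emph{markers of type $i$}. The translates of the boundaries of the copies of $W$ added in the last step are called \emph{caps}. A marker $g\partial W_i$ is identified with $S^3$ by means of $g$, uniquely up to $W$. It thus contains well-defined plane circles and well-defined \emph{attaching sets}, namely the $W$-translates of $\partial Y_i$. The attaching sets are Cantor sets and are disjoint from the plane circles. Two distinct spheres are called \emph{adjacent} if their intersection is infinite and totally disconnected.

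\begin{proposition}[Spheres in an envelope]\label{Spheres}
\begin{enumerate}[(i)]
\item The spheres in $\partial R^+$ are precisely the markers and the caps. None of them meets a translate of $\partial B$.
\item The circles in which a marker meets other spheres are precisely its plane circles.
\item If two spheres are adjacent, then they are markers in the same translate of $\partial R$, and their intersection lies in an attaching set of each of them.
\item Every marker is adjacent to another one. The markers in $\partial R$ form a connected graph under adjacency, and their union is dense in $\partial R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{TreeProp}.(iii) successively to $R^+$, $R$ and $B^*$, whose edge groups have circles, Cantor sets and empty sets as boundaries. This shows that a sphere lies in a cap, a marker, a translate of $\partial B$ or a Cantor set. The last two cases are impossible, and in the first two we have equality by invariance of domain. Proposition \ref{TreeProp}.(ii) gives the following facts.
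\begin{enumerate}[(a)]
\item Distinct translates of $\partial R$ are disjoint. A cap meets a translate of $\partial R$ either not at all or in a plane circle of one of its markers, and each plane circle arises from exactly one cap. Two distinct caps can meet only inside two distinct plane circles of one translate of $\partial R$.
\item In $\partial R$, a marker meets a translate of $\partial B^*$ either not at all or in one of its attaching sets. Two distinct markers can meet only inside an attaching set of each.
\item In $\partial B^*$, the translates of $\partial B$ are disjoint from the translates of $\partial Y_i$.
\end{enumerate}
These facts imply the second claim of (i). By (b), a plane circle is disjoint from all markers except its own. Hence a cap meets a marker in a plane circle or not at all, and by Lemma \ref{Pattern} two distinct caps meet in a finite set. This proves (ii) and (iii).

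The markers $\partial W_i$ with $i\in I$ are pairwise adjacent, since they all contain $\partial\langle y_1,y_2\rangle$. Their component in the adjacency graph is invariant under every $W_i$, and these groups generate $R$. The component thus consists of all markers in $\partial R$. Their union is dense, because $R$ acts minimally on its boundary.
\end{proof}

\section{The graph and its boundary}\label{SecMain}

In this section we construct $X$ and $\Lambda$, prove parts (i) and (ii) of Theorem \ref{Main}, and show that homeomorphisms of $\partial X$ are locally given by group elements. We write $\Res(G)$ for the intersection of all finite index subgroups of a group $G$. Note that $\Res(G')\subset\Res(G)$ whenever $G'\le G$, with equality if the index is finite.

\subsection{Surfaces which survive in finite index subgroups}

\begin{construction}[Forcing a group into the finite residual]\label{Natural}
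Let $M$ be the group from Theorem \ref{NonRF}. Then $\Res(M)$ is a non-trivial normal subgroup of a torsion-free non-elementary hyperbolic group, hence not cyclic. By Theorem \ref{Malnormal}.(i) it contains an element $m\ne e$ such that $\langle m\rangle$ is malnormal in $M$.

Given a torsion-free hyperbolic group $G$ with finitely many non-trivial generators $g_j$, we amalgamate one copy of $M$ to $G$ for each $j$, by identifying $m$ with $g_j$. We denote the result by $G^\natural$. This is a discrete separated graph of groups in which $G$ is black. Thus $G^\natural$ is torsion-free hyperbolic and $G$ is malnormal in it. Moreover,
\[
G\subset\Res(G^\natural),\qquad\cd G^\natural\le\max\{\cd G,2\},
\]
and every class in $H^2(G;L)$ extends to $G^\natural$.
\end{construction}

\begin{construction}[The groups $C$ and $A$]\label{CA}
Let $\Sigma=\langle a_1,b_1,a_2,b_2\mid[a_1,b_1][a_2,b_2]\rangle$, with fundamental class $[\Sigma]\in H_2(\Sigma;\Z)$, and set $C:=\Sigma^\natural$. We fix $\varepsilon\in H^2(C;\Z)$ with $\langle\varepsilon,[\Sigma]\rangle=1$. By Theorem \ref{Dimension} we have $\dim\partial C\le1$.

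Let $Q$ be the $3$-manifold from Theorem \ref{Cobordism}, and denote its five boundary subgroups by $\Sigma_0,\Sigma_1,\Sigma_1',\Sigma_2,\Sigma_2'$. We identify each of them with $\Sigma$, reversing the boundary orientation for $\Sigma_0$ and preserving it for the others. Then
\[
[\Sigma_0]=[\Sigma_1]+[\Sigma_1']+[\Sigma_2]+[\Sigma_2']\quad\text{in }H_2(Q;\Z).
\]
Consider the graph of groups with one white vertex group $\pi_1Q$, three black vertex groups $C_0,C_1,C_2$ which are copies of $C$, and five edges. The edges identify $\Sigma_0$ with $\Sigma\le C_0$, both $\Sigma_1$ and $\Sigma_1'$ with $\Sigma\le C_1$, and both $\Sigma_2$ and $\Sigma_2'$ with $\Sigma\le C_2$. It is discrete and separated. Let $A_0$ be its fundamental group and set $A:=A_0^\natural$.

The groups $C_0,C_1,C_2$ form an almost malnormal family in $A$. Since $\cd A\le3$, we have $\dim\partial A\le2$, so $\partial A$ contains no sphere. If $c_i\in H_2(A_0;\Z)$ denotes the class of $\Sigma\le C_i$, then
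\begin{equation}\label{Homology}
c_0=2c_1+2c_2.
\end{equation}
\end{construction}

\begin{notation}[Lattices and extensions]\label{Lattices}
Let $\zeta:=(1+\sqrt{-15})/4$, and set $\zeta_0:=1$, $\zeta_1:=\zeta$ and $\zeta_2:=\bar\zeta$. These numbers have modulus one and satisfy
\begin{equation}\label{Zeta}
\zeta_0=2\zeta_1+2\zeta_2.
\end{equation}
The minimal polynomial of $\zeta$ is $2x^2-x+2$, so $\zeta$ is not an algebraic integer. We consider the following lattices in $\C$, all contained in $\Q(\zeta)$:
\[
L:=\Z\zeta_1\oplus\Z\zeta_2,\qquad L_i:=\zeta_i^{-1}L,\qquad L_J:=L_0+L_1+L_2,\qquad L_D:=2\Z\oplus\Z\bar\zeta^2.
\]
Each $L_i$ contains $1$, and $L_D$ has index two in $L_1=\Z\oplus\Z\bar\zeta^2$.

Let $C[\Z]$ be the central extension of $C$ with class $\varepsilon$. For a lattice $L'\supset\Z$, let $C[L']$ be its pushout along $\Z\to L'$, so that inclusions of lattices induce inclusions of these groups. We set
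\[
D:=C[L_1]/L_D=C[\Z]/2\Z.
\]
This is a central extension of $C$ by $\Z/2\Z$, hence a hyperbolic group with $\partial D=\partial C$. For any lifts $\tilde a_k,\tilde b_k\in D$ of the generators of $\Sigma$,
\begin{equation}\label{Involution}
[\tilde a_1,\tilde b_1][\tilde a_2,\tilde b_2]\quad\text{has order two.}
\end{equation}
\end{notation}

\begin{lemma}\label{EulerClass}
There is a class in $H^2(A;L)$ whose restriction to $C_i$ is $\zeta_i\varepsilon$ for $i=0,1,2$.
\end{lemma}

\begin{proof}
The sequence $H^2(Q;L)\to H^2(\partial Q;L)\to H^3(Q,\partial Q;L)\cong L$ is exact. By \eqref{Zeta} there is therefore a class on $Q$ which takes the values $\zeta_0,\zeta_1,\zeta_1,\zeta_2,\zeta_2$ on $[\Sigma_0],[\Sigma_1],[\Sigma_1'],[\Sigma_2],[\Sigma_2']$. It agrees with the classes $\zeta_i\varepsilon$ on the edge groups of $A_0$. By Remark \ref{MV} we obtain a class on $A_0$, and this class extends to $A$.
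\end{proof}

\subsection{Construction of the example}

\begin{construction}[The group $\Gamma$]\label{Gamma}
Apply Construction \ref{Envelope} to $A$ and to $D$, with disjoint index sets $I_A$ and $I_D$. We do this in such a way that \emph{all} the groups $Y_i$ with $i\in I_A\sqcup I_D$ together form an almost malnormal family in $\widehat W$. We obtain envelopes $R_A\le R_A^+$ and $R_D\le R_D^+$. We define three vertex groups.
\begin{itemize}
\item $\Gamma_J:=C[L_J]$.
\item $\Gamma_A$ is a central extension of $R_A^+$ by $L$ whose class extends the class of Lemma \ref{EulerClass}.
\item $\Gamma_D$ is a central extension of $R_D^+$ by $L_D$ in which the preimage of $D$ is $C[L_1]$.
\end{itemize}
By Lemma \ref{EulerClass} there are isomorphisms $\psi_i$ from $C[L_i]\le\Gamma_J$ onto the preimage of $C_i$ in $\Gamma_A$ which induce the given identification $C\cong C_i$ and multiply the central subgroup $L_i$ by $\zeta_i$. We join $\Gamma_J$ to $\Gamma_A$ by three edges, using $\psi_0$, $\psi_1$ and $\psi_2$, and we join $\Gamma_J$ to $\Gamma_D$ by one edge with group $C[L_1]$. The fundamental group $\Gamma$ is generated by the vertex groups and by stable letters $t_1,t_2$. With $t_0:=e$ we have
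\[
t_ixt_i^{-1}=\psi_i(x)\qquad(x\in C[L_i],\ i=0,1,2).
\]
We color $\Gamma_J$ black and the other two vertices white, and take $L_J$, $L$ and $L_D$ as the normal subgroups $K_v$. The family $C_0,C_1,C_2$ is almost malnormal in $R_A^+$, and $D$ is almost malnormal in $R_D^+$, so this graph of groups is separated.

From now on $X$ denotes the associated hyperbolic graph and $Z:=\partial X$. We regard $\partial C$, $\partial R_A^+$ and $\partial R_D^+$ as the limit sets of the vertex spaces of $\Gamma_J$, $\Gamma_A$ and $\Gamma_D$. Then $\partial D=\partial C$ and $t_i\partial C=\partial C_i$, and the map $t_i\colon\partial C\to\partial C_i$ is equivariant with respect to $C\cong C_i$.
\end{construction}

\begin{proof}[Proof of Theorem \ref{Main}.(i)]
Define $\theta\colon\Gamma\to\mathrm U(1)\subset\mathrm O(\C)$ to be trivial on the three vertex groups, with $\theta(t_i)=\zeta_i$. Let $v$ be one of the three base vertices of the Bass--Serre tree, and let $x$ be a vertex of $\gamma X_v$. Then $\Gamma_x=\gamma K_v\gamma^{-1}$, and we set
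\[
\lambda_x(\gamma k\gamma^{-1}):=\theta(\gamma)k\qquad(k\in K_v\subset\C).
\]
This is well-defined, since $K_v$ is central in $\Gamma_v$ and $\theta(\Gamma_v)=1$. Property (E1) is clear. Property (E2) holds since $t_ikt_i^{-1}=\zeta_ik$ for $k\in L_i$, and since the fourth edge identifies the two copies of $L_D$ by the identity. Proposition \ref{Cut} now yields an approximate subgroup $\Lambda\subset\Gamma$ which acts geometrically on $X$.

By (E2) all maps $\lambda_x$ agree on the kernel of the action of $\Gamma$. By (E1) the image of this kernel is a subgroup of $L$ which is invariant under multiplication by $\zeta$. It is trivial, because $\zeta$ is not an algebraic integer. Thus $\Lambda\subset\Is(X)$, and the remaining claims follow from the characterization of geometric isometric actions and the Milnor--Schwarz lemma in \cite[Sec.\ 4.1 and 4.5]{CHT}.
\end{proof}

\subsection{Homeomorphisms of the boundary}

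We extend the terms \emph{marker} and \emph{cap} to their $\Gamma$-translates in $Z$. A \emph{piece} is a $\Gamma$-translate of $\partial R_A$ or of $\partial R_D$. We write $\Theta(Y)$ for the space of triples of distinct points of a space $Y$.

\begin{proposition}[Topological rigidity]\label{Rigidity}
Let $\varphi\in\Homeo(Z)$.
\begin{enumerate}[(i)]
\item $\varphi$ permutes the markers, and on each marker it agrees with an element of $\Gamma$.
\item $\varphi$ permutes the pieces.
\item If $R\in\{R_A,R_D\}$ and $\varphi$ preserves $\partial R$, then $\varphi$ agrees on $\partial R$ with a unique element of $R$.
\end{enumerate}
Moreover, if $\cK\subset\Theta(Z)$ is compact, then only finitely many pieces contain a triple from $\cK$.
\end{proposition}

\begin{proof}
The edge spaces of $X$ have boundaries of dimension at most one. By Proposition \ref{TreeProp}.(iii) every sphere in $Z$ thus lies in the limit set of a white vertex space, and so it is a marker or a cap. The limit sets of two distinct white vertex spaces meet only inside translates of $\partial A$ or $\partial D$, which the spheres avoid. Hence spheres from distinct vertex spaces are disjoint, and the description of intersections in Proposition \ref{Spheres} remains valid in $Z$.

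In particular, the markers are precisely the spheres which are adjacent to another sphere. The pieces are precisely the closures of the unions of the markers in the components of the adjacency graph. This proves (ii) and the first claim of (i).

Let $S=\gamma\partial W_i$ be a marker and write $\varphi(S)=\gamma'\partial W_j$. By Proposition \ref{Spheres}.(ii) the homeomorphism $w:=\gamma'^{-1}\varphi\gamma$ of $S^3$ permutes the plane circles, so $w\in\widehat W$ by Lemma \ref{Pattern}. Let $S'$ be adjacent to $S$. Then $S\cap S'$ lies in an attaching set of $S$, and its image lies in an attaching set of $\varphi(S)$. Thus $ww_1\partial Y_i\cap w_2\partial Y_j\ne\emptyset$ for some $w_1,w_2\in W$. By almost malnormality in $\widehat W$ we get $i=j$ and $w_2^{-1}ww_1\in Y_i$. Hence $w\in W$, and (i) follows.

For (iii), write $R=R(B)$. We first claim that an element $r\in R$ which fixes infinitely many points of an attaching set is trivial. After conjugating, the attaching set is $\partial Y_i\subset\partial B^*$. Since $B^*$ is almost malnormal in $R$ we have $r\in B^*$, and since $Y_i$ is a free factor of $B^*$ we have $r\in Y_i$. A non-trivial element of the free group $Y_i$ fixes only two points of $\partial Y_i$, and the claim follows.

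Now let $S\subset\partial R$ be a marker. By (i), $\varphi$ agrees on $S$ with an element of $\Gamma$, and this element maps $S$ into $\partial R$. It therefore preserves the vertex space containing $R$ and, by almost malnormality of $R$ in $R^+$, acts on it as an element $r_S\in R$. If $S$ and $S'$ are adjacent, then $r_S^{-1}r_{S'}$ fixes $S\cap S'$ pointwise, so $r_S=r_{S'}$ by the claim. By Proposition \ref{Spheres}.(iv) the element $r_S$ is independent of $S$ and agrees with $\varphi$ on all of $\partial R$. It is unique by the claim.

Finally, the pieces are the limit sets of the cosets of $R_A$ and $R_D$ in the white vertex spaces. These cosets are pairwise disjoint and uniformly quasi-convex in $X$. If the limit set of one of them contains a triple from $\cK$, then the coset meets a ball which depends only on $\cK$. Such a ball has only finitely many vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}.(ii)]
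Let $F\subset Z$ be finite. For every sphere $S$ the set $S\setminus F$ is connected. Adjacent markers have infinitely many points in common, so by Proposition \ref{Spheres}.(iv) the set $P\setminus F$ is connected for every piece $P$. A cap shares a circle with each piece to which it is attached, and the pieces which contain a given translate of $\partial C$ share this infinite set. The Bass--Serre trees of $R_A^+$, $R_D^+$ and $\Gamma$ are connected, so the union of all pieces and caps remains connected after removing $F$. This union is infinite and $\Gamma$-invariant, hence dense in $Z$, because $\Gamma$ acts cocompactly on $X$. Thus $Z\setminus F$ is connected.
\end{proof}

\begin{remark}[Infinitely many boundaries]\label{Many}
Markers are defined in terms of the topology of $Z$, and by Proposition \ref{Rigidity}.(i) the group $\Homeo(Z)$ has exactly $|I_A|+|I_D|$ orbits of markers. This number is thus a topological invariant of $Z$. It can be made arbitrarily large by enlarging the generating families in Construction \ref{Envelope}. This proves the final statement of Theorem \ref{Main}.
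\end{remark}

\section{The obstruction to laminarity}\label{SecObstruction}

It remains to prove Theorem \ref{Main}.(iii). Assume for contradiction that a laminar hyperbolic approximate group $(\Xi,\Delta)$, where $\Delta=\Xi^\infty$, has boundary homeomorphic to $Z$. Commensurable approximate groups have the same internal quasi-isometry type \cite[Sec.\ 3.3]{CHT}, so we may assume that there is a good model $\tau\colon\Delta\to H$. Note that $\ker\tau\subset\Xi$. The boundary action \cite[Sec.\ 5.3]{CHT} is an action of the group $\Delta$ on $Z$ by homeomorphisms. For the case of a hyperbolic group the reader may take $\Xi=\Delta$ and $H=\{e\}$ throughout.

\subsection{Stabilizers of pieces}

\begin{lemma}[Dynamics on triples]\label{Triples}
\begin{enumerate}[(i)]
\item If $\cK\subset\Theta(Z)$ is compact, then only finitely many $\delta\in\Xi$ satisfy $\delta\cK\cap\cK\ne\emptyset$.
\item There is a compact set $\cK_0\subset\Theta(Z)$ such that every triple can be moved into $\cK_0$ by an element of $\Xi$.
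\end{enumerate}
\end{lemma}

\begin{proof}
Let $X'$ be an apogee for $\Xi$. The boundary action is induced by the left-regular quasi-action on $X'$, which is geometric \cite[Sec.\ 4.4]{CHT}. Assign to each triple a center of a corresponding ideal triangle in $X'$. A set of triples is relatively compact if and only if its set of centers is bounded. The elements of $\Xi$ act on $X'$ by uniform quasi-isometries, so by the Morse lemma they respect centers up to a uniform error. Now (i) follows from properness and (ii) from coboundedness of the quasi-action.
\end{proof}

\begin{notation}\label{Charts}
Let $P=\gamma\partial R$ be a piece, where $\gamma\in\Gamma$ and $R\in\{R_A,R_D\}$, and let $\Delta_P$ be its stabilizer in $\Delta$. By Proposition \ref{Rigidity}.(iii) there is a homomorphism $\pi\colon\Delta_P\to R$, depending on $\gamma$, such that
\[
\delta\gamma\xi=\gamma\pi(\delta)\xi\qquad(\delta\in\Delta_P,\ \xi\in\partial R).
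\]
Its kernel $K_P$ is the pointwise stabilizer of $P$. We set $F_P:=K_P\cap\ker\tau$, which is a normal subgroup of $\Delta_P$, and denote by $N_P$ the centralizer of $F_P$ in $\Delta_P$.
\end{notation}

\begin{lemma}\label{Stabilizers}
\begin{enumerate}[(i)]
\item The groups $F_P$ are finite, of order bounded independently of $P$. In particular, $N_P$ has finite index in $\Delta_P$.
\item $\pi(\Delta_P)$ has finite index in $R$.
\item $\tau(K_P)$ is discrete and cocompact in $\overline{\tau(\Delta_P)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $F_P$ fixes a triple. Some conjugate of $F_P$ thus fixes a triple in $\cK_0$, and it is still contained in $\ker\tau\subset\Xi$. The claim follows from Lemma \ref{Triples}.(i).

(ii) By Proposition \ref{Rigidity} only finitely many of the pieces $\delta P$ with $\delta\in\Xi$ contain a triple from $\cK_0$. Write them as $\delta_1P,\dots,\delta_nP$ with $\delta_j\in\Xi$, and set $\cK_1:=\Theta(P)\cap\bigcup_j\delta_j^{-1}\cK_0$. Given a triple $t\in\Theta(P)$, choose $\delta\in\Xi$ with $\delta t\in\cK_0$. Then $\delta P=\delta_jP$ for some $j$, and the element $\delta_j^{-1}\delta\in\Xi^2\cap\Delta_P$ moves $t$ into the compact set $\cK_1$. We apply this to all triples in one orbit of the action of $R$ on $\Theta(\partial R)\cong\Theta(P)$. Since this action is proper, we find a finite set $\Phi\subset R$ such that
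\[
R=\pi(\Xi^2\cap\Delta_P)\,\Phi.
\]
This proves (ii).

(iii) Lifting $\Phi\cap\pi(\Delta_P)$ to a finite set $\Phi'\subset\Delta_P$ we obtain $\Delta_P=(\Xi^2\cap\Delta_P)\Phi'K_P$. Thus $\tau(\Delta_P)$ lies in the product of a compact set with $\tau(K_P)$. Moreover, if $U$ is as in Definition \ref{DefLaminar}, then $\tau(K_P)\cap U\subset\tau(K_P\cap\Xi)$, which is finite by Lemma \ref{Triples}.(i). Hence $\tau(K_P)$ is discrete, and (iii) follows.
\end{proof}

The next lemma is the point at which the good model meets the failure of residual finiteness.

\begin{lemma}[Lifting the finite residual]\label{Lifting}
Let $G\le R$ be finitely generated and let $N$ be a finite index subgroup of $\pi^{-1}(G)$. Then $\Res(G)\subset\pi(N\cap\ker\tau)$.
\end{lemma}

\begin{proof}
By Lemma \ref{Stabilizers}.(ii) the group $\pi(N)$ has finite index in $G$. It is thus finitely generated, and $\Res(\pi(N))=\Res(G)$. Since $N\cap K_P$ has finite index in $K_P$, Lemma \ref{Stabilizers}.(iii) shows that $\tau(N\cap K_P)$ is a discrete cocompact subgroup of $\overline{\tau(N)}$. It is normalized by $\tau(N)$ and hence by its closure. Therefore $\tau$ induces a homomorphism
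\[
\pi(N)\cong N/(N\cap K_P)\longrightarrow\overline{\tau(N)}\big/\tau(N\cap K_P)
\]
into a compact group, with kernel $\pi(N\cap\ker\tau)$. Finitely generated subgroups of compact groups are residually finite (Remark \ref{Malcev}), so this kernel contains $\Res(\pi(N))$.
\end{proof}

\subsection{The contradiction}

\begin{construction}[Lifts of the surface relation]\label{Elements}
Let $\gamma\in\Gamma$. The set $\gamma\partial C$ lies in only finitely many pieces, by the last statement of Proposition \ref{Rigidity}, and these are permuted by its stabilizer in $\Delta$. Let $E(\gamma)$ be the group of those $\delta\in\Delta$ which preserve $\gamma\partial C$ and lie in $N_{P'}$ for every piece $P'\supset\gamma\partial C$. By Lemma \ref{Stabilizers}.(i) it has finite index in the stabilizer of $\gamma\partial C$.

One of these pieces is $\gamma\partial R_A$, and we let $\pi$ be the corresponding homomorphism. As $\partial C=\partial C_0$ and $C_0$ is almost malnormal in $R_A$, the group $E(\gamma)$ is a finite index subgroup of $\pi^{-1}(C_0)$. Since $\Sigma\subset\Res(C)$, Lemma \ref{Lifting} provides elements $\alpha_k(\gamma),\beta_k(\gamma)\in E(\gamma)\cap\ker\tau$, for $k=1,2$, such that
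\begin{equation}\label{Action}
\alpha_k(\gamma)\gamma\xi=\gamma a_k\xi\quad\text{and}\quad\beta_k(\gamma)\gamma\xi=\gamma b_k\xi\qquad(\xi\in\partial C).
\end{equation}
We fix such elements for every $\gamma\in\Gamma$ and define
\[
x(\gamma):=[\alpha_1(\gamma),\beta_1(\gamma)]\,[\alpha_2(\gamma),\beta_2(\gamma)]\in\Delta.
\]
\end{construction}

\begin{lemma}[The doubling relation]\label{Doubling}
Let $\gamma\in\Gamma$ and $P:=\gamma\partial R_A$. Then $x(\gamma)$, $x(\gamma t_1)$ and $x(\gamma t_2)$ lie in the center of $F_P$, and
\[
x(\gamma)=\big(x(\gamma t_1)\,x(\gamma t_2)\big)^2.
\]
\end{lemma}

\begin{proof}
Let $\pi\colon\Delta_P\to R_A$ be defined by means of $\gamma$. Since $A_0\subset\Res(A)\subset\Res(R_A)$, Lemma \ref{Lifting} shows that the group
\[
\widetilde A_0:=N_P\cap\ker\tau\cap\pi^{-1}(A_0)
\]
maps onto $A_0$. The kernel is $N_P\cap F_P$, which is the center $Z(F_P)$, and it is central in $\widetilde A_0$. Let $\eta\in H^2(A_0;Z(F_P))$ be the class of this central extension.

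For $i=0,1,2$ we have $\gamma t_i\partial C=\gamma\partial C_i\subset P$, so $\alpha_k(\gamma t_i)$ and $\beta_k(\gamma t_i)$ lie in $N_P\cap\ker\tau$. Their images under $\pi$ preserve $\partial C_i$ and hence lie in $C_i$. The torsion-free non-elementary hyperbolic group $C$ acts faithfully on its boundary, so by \eqref{Action} these images are the generators $a_k,b_k$ of $\Sigma\le C_i$. Thus $x(\gamma t_i)$ is a lift of the relator of this surface group to $\widetilde A_0$. It therefore lies in $Z(F_P)$ and equals $\langle\eta,c_i\rangle$, up to a sign convention which does not depend on $i$. The lemma now follows by evaluating $\eta$ on \eqref{Homology}.
\end{proof}

\begin{lemma}[Parity]\label{Even}
Every $x(\gamma)$ has even order.
\end{lemma}

\begin{proof}
The order is finite by Lemma \ref{Doubling}. The piece $P':=\gamma\partial R_D$ contains $\gamma\partial D=\gamma\partial C$, so $E(\gamma)\le\Delta_{P'}$. Let $\pi'\colon\Delta_{P'}\to R_D$ be defined by means of $\gamma$. The images of $\alpha_k(\gamma)$ and $\beta_k(\gamma)$ preserve $\partial D$ and hence lie in $D$. By \eqref{Action} they are lifts of $a_k,b_k\in C$. Thus $\pi'(x(\gamma))$ has order two by \eqref{Involution}.
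\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}.(iii)]
By Lemma \ref{Doubling} and Lemma \ref{Stabilizers}.(i) the orders of the elements $x(\gamma)$ are bounded. Let $2^n$ be the largest power of two which divides one of these orders, say the order of $x(\gamma)$. By Lemma \ref{Even} we have $n\ge1$. The elements $x(\gamma t_1)$ and $x(\gamma t_2)$ commute, so the order of their product is not divisible by $2^{n+1}$. The order of the square of this product is then not divisible by $2^n$. By Lemma \ref{Doubling} this square is $x(\gamma)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MainCor}]
A geometrically finitely-generated approximate group which is quasi-isometric to $\Lambda$ is hyperbolic with boundary $Z$, and so it is not laminar. This proves (i). A uniform model set in a compactly generated locally compact second countable group $G$ is laminar, and it is geometrically finitely-generated and quasi-isometric to $G$ \cite[Sec.\ 2.5, 4.1 and 4.5]{CHT}. Thus (ii) follows from (i).
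\end{proof}

\appendix

\section{Background from geometric group theory}\label{Background}

This appendix records the results from the literature which are used above, in the form in which we need them.

\begin{theorem}[Failure of residual finiteness]\label{NonRF}
There is a torsion-free hyperbolic group of cohomological dimension $2$ which is not residually finite.
\end{theorem}

The first torsion-free hyperbolic group which is not residually finite appears in \cite{OpenAI}. Two-dimensional examples which are not even sofic are constructed by Sandhu and Thom \cite{SandhuThom} and by Lee and Miasnikov \cite{LeeMiasnikov}.

\begin{remark}[Quasi-convex subgroups]\label{QCFacts}
Quasi-convex subgroups $H,H'$ of a hyperbolic group satisfy $\partial H\cap\partial H'=\partial(H\cap H')$, see \cite{GMRS}. A finite family $(H_i)$ is therefore almost malnormal in the sense of Section \ref{SecTrees} if and only if $gH_ig^{-1}\cap H_j$ is finite unless $i=j$ and $g\in H_i$. In this case the nearest point projection of one coset of the family to another one has uniformly bounded diameter. For torsion-free groups we omit the word ``almost''.
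\end{remark}

\begin{theorem}[Malnormal free subgroups]\label{Malnormal}
\begin{enumerate}[(i)]
\item Every non-cyclic subgroup of a torsion-free hyperbolic group $G$ contains a free group of rank $2$ which is malnormal and quasi-convex in $G$ \textup{\cite[Thm.\ C]{Kapovich}}.
\item A non-elementary hyperbolic group without non-trivial finite normal subgroups contains almost malnormal quasi-convex free subgroups of every finite rank \textup{\cite[Thm.\ 2.24]{DGO}}.
\end{enumerate}
\end{theorem}

\begin{theorem}[Combination theorem, \cite{BF}, see also \cite{KS}]\label{BF}
Consider a tree of uniformly hyperbolic spaces whose edge spaces are uniformly quasi-isometrically embedded. Assume that for every $\rho$ the $\rho$-thin hallways of length four have bounded girth. Then the total space is hyperbolic.
\end{theorem}

Here a $\rho$-thin hallway of length four may be thought of as a pair of lifts of an embedded path of four edges in the tree, which move by at most $\rho$ in each vertex space. Its girth is the distance between the two lifts in the middle. The hypothesis is a special case of the flaring condition of \cite{BF}.

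\begin{theorem}[Dimension]\label{Dimension}
\begin{enumerate}[(i)]
\item A non-trivial torsion-free hyperbolic group $G$ satisfies $\dim\partial G=\cd G-1$ \textup{\cite{BM}}.
\item The complement of a closed subset of $S^3$ of dimension at most one is connected and dense \textup{\cite[Ch.\ IV]{HW}}.
\end{enumerate}
\end{theorem}

\begin{theorem}[A hyperbolic cobordism]\label{Cobordism}
There is a compact connected oriented hyperbolic $3$-manifold $Q$ whose boundary is totally geodesic and consists of five surfaces of genus two. The group $\pi_1Q$ is hyperbolic of cohomological dimension $2$, and its five boundary subgroups form a malnormal family of quasi-convex subgroups.
\end{theorem}

\begin{proof}
Remove five disjoint open solid tori from $S^3$, and choose five disjoint proper arcs, each joining one of the boundary tori to itself. By a theorem of Myers \cite[Thm.\ 1.1]{Myers} the arcs can be homotoped so that their exterior $Q$ is irreducible, boundary-irreducible, atoroidal and anannular. By Thurston's hyperbolization theorem \cite{Thurston}, $Q$ is hyperbolic with totally geodesic boundary. Distinct boundary planes of its universal cover have disjoint circles at infinity, which gives malnormality.
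\end{proof}

\begin{remark}[Subgroups of compact groups]\label{Malcev}
By the Peter--Weyl theorem, the points of a compact group are separated by finite-dimensional representations. By Malcev's theorem, finitely generated linear groups are residually finite. Hence every finitely generated subgroup of a compact group is residually finite.
\end{remark}

\end{document}
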